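\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\mov}{\mathrm{mov}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Tr}{\operatorname{Tr}}

\title[Integrality of FJRW invariants]{Integrality of Fan--Jarvis--Ruan--Witten invariants at split primes}
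\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an integrality theorem, in every genus, for the narrow FJRW invariants of an arbitrary Landau--Ginzburg orbifold $(W,G)$. If the prime $p$ is $1$ modulo the exponent of $G$, the correlation functions have $p$-adically bounded expansions in exponential coordinates determined by Morita's Gamma function. The genus zero two-point functions also satisfy the $p$-part of the Gopakumar--Vafa multiple cover formula. The proof evaluates a permutation-equivariant $K$-theoretic invariant and uses no mirror symmetry.
\end{abstract}

\maketitle

\section{Introduction}

Let $W\in\mathbb C[X_1,\dots,X_N]$ be a nondegenerate quasi-homogeneous polynomial with charges $q_j\in(0,\frac12]$. Let $G$ be a finite group of diagonal symmetries of $W$ containing $J=(e^{2\pi iq_j})_j$. Write $\gamma\in G$ as $(e^{2\pi i\Theta_j(\gamma)})_j$ with $0\le\Theta_j(\gamma)<1$, and set $\deg\gamma=\sum_j(\Theta_j(\gamma)-q_j)$. The element $\gamma$ is \emph{narrow} if no $\Theta_j(\gamma)$ vanishes. For narrow $\vec\gamma=(\gamma_1,\dots,\gamma_k)$, the moduli stack $\cW_{g,\vec\gamma}$ of $G$-spin curves has a virtual class. Integrals against it are the Fan--Jarvis--Ruan--Witten (FJRW) invariants \cite{FJR,PV,CLL}.

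Fix narrow elements $\phi_1,\dots,\phi_s$ of degree one, and let $2g-2+k>0$. Let $\kappa$ be a monomial in Chern classes of vector bundles on $\M_{g,k}$, for instance $1$ or a product of $\psi$ and $\lambda$ classes. The \emph{correlation functions} are
\begin{equation}\label{eq:F}
F_{g,\vec\gamma}(\kappa;t):=\sum_{n\in\mathbb N^s}\frac{t^n}{n!}\,I_n,
\qquad
I_n:=\int_{[\cW_{g,(\vec\gamma,\phi^n)}]^{\vir}}\pi^*\kappa\in\Q .
\end{equation}
Here $\phi^n$ lists each $\phi_a$ exactly $n_a$ times, and $\pi$ is the forgetful map to $\M_{g,k}$. For $(g,k)=(0,2)$ we define $F_{0,\vec\gamma}(t)$ in the same way, with integrand $1$ and $n\neq0$.

In the Gromov--Witten theory of a Calabi--Yau variety the $\phi_a$ are divisors, and the divisor equation turns \eqref{eq:F} into a series in the $e^{t_a}$. Its denominators are governed by Gopakumar--Vafa integrality \cite{GV}, which Ionel and Parker proved in dimension three, and in genus zero in all dimensions \cite{IP}. For $p$-adic forms of this integrality see \cite{KSV,BLP}. A Landau--Ginzburg orbifold has no curve classes and no divisor equation, and the factorials in \eqref{eq:F} do not cancel. For the Fermat quintic with $G=\langle J\rangle$ and $\phi=J^2$, the genus zero three-point function is proportional to
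\begin{equation}\label{eq:quintic}
1\pm\frac13\Big(\frac t5\Big)^5+\frac{1195}{6048}\Big(\frac t5\Big)^{10}+\cdots,
\end{equation}
with a sign depending on conventions \cite{HKQ,CR}. The problem is to find the integrality property that these series satisfy. To our knowledge none was known for general $(W,G)$, even in genus zero.

We solve this problem at every \emph{split} prime, meaning a prime $p$ congruent to $1$ modulo the exponent of $G$. Let $\Gamma_p$ be Morita's Gamma function. For narrow $\alpha$ and $\beta$ put
\[
u(\alpha,\beta):=-\prod_{j=1}^N\frac{\Gamma_p(\Theta_j(\alpha))}{\Gamma_p(\Theta_j(\beta))}\in\Z_p^\times,
\qquad u_a:=u(J,\phi_a).
\]
Let $R$ be the ring of Witt vectors of $\overline{\mathbb F}_p$, with Frobenius $\sigma$. Choose $\Omega_a\in R^\times$ with $\sigma(\Omega_a)=u_a\Omega_a$. Such an element exists and is unique up to $\Z_p^\times$. The substitutes for the Novikov variables are
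\[
Q_a:=\exp(\Omega_at_a).
\]
We abbreviate $R[\![Q_1-1,\dots,Q_s-1]\!]$ to $R[\![Q-1]\!]$.

\begin{theorem}\label{thm:main}
Let $2g-2+k>0$. There is a positive integer $\Delta$, depending only on $g$ and $k$, such that for all $W,G,\vec\gamma,\phi_a,\kappa$ as above and every split prime $p$,
\[
\Delta\cdot F_{g,\vec\gamma}(\kappa;t)\in R[\![Q-1]\!].
\]
If $p>2g+1$, and in particular if $g=0$, one can take $\Delta=1$.
\end{theorem}

\begin{theorem}\label{thm:two}
Let $\alpha,\beta$ be narrow with $\deg\beta=\deg\alpha+1$, and let $F=F_{0,(\alpha,\beta^{-1})}$. For every split prime $p$,
\[
F(t_1,\dots,t_s)-\frac{u(\alpha,\beta)}{p}\,F\Big(\frac{pt_1}{u_1},\dots,\frac{pt_s}{u_s}\Big)\in R[\![Q-1]\!].
\]
\end{theorem}

The degree condition in Theorem~\ref{thm:two} says that the virtual dimension is zero. To compare with Gromov--Witten theory, put $f=\Omega F$, where $\Omega\in R^\times$ satisfies $\sigma(\Omega)=u(\alpha,\beta)\Omega$. The theorem says that $f(Q)-p^{-1}f^\sigma(Q^p)$ is integral. This is the $p$-part of the M\"obius inversion of the two-point multiple cover formula $\sum_d n_d\sum_r Q^{rd}/r$. Normalizations of FJRW invariants differ by signs and by factors prime to $p$, and these affect neither theorem.

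\begin{corollary}\label{cor}
In the setting of Theorem~\ref{thm:main}:
\begin{enumerate}
\item \emph{(Divisor equation.)} There is a unique $R$-valued measure $\mu$ on $\Z_p^s$ such that $\Delta I_n=\Omega_1^{n_1}\cdots\Omega_s^{n_s}\int z^n\,d\mu(z)$ for all $n$.
\item \emph{(Kummer congruences.)} If $s=1$, then for all $n,l\ge0$,
\[
\Delta\sum_{i=0}^l\binom li(-u_1)^{l-i}I_{n+i(p-1)}\equiv0 \pmod{p^{\min(n,l)}}.
\]
\item If $s=1$, then $F_{g,\vec\gamma}(\kappa;t)$ is constant or transcendental over $\Q(t)$.
\end{enumerate}
\end{corollary}

Some condition on $p$ is necessary. By \eqref{eq:quintic}, no substitution $t=cx+O(x^2)$ with $c$ a unit makes the quintic three-point function $3$-integral. We prove nothing at non-split primes or for broad insertions. Nor do we prove multiple cover formulas in positive genus or with fewer than two insertions.

The shape of Theorem~\ref{thm:main} is familiar from Katz's work on Serre--Tate expansions of modular forms at ordinary CM points \cite{Katz}. That work is closest to ours for the simple elliptic singularities whose correlation functions are known to be expansions of quasi-modular forms \cite{SZ}. Morita's function appears in quantum cohomology in \cite{BPS}.

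Our proof uses the analysis of twisted sectors by Givental and Tonita \cite{GT}, in Givental's permutation-equivariant form \cite{Giv}. Cazaux carried this analysis over to Fermat singularities \cite{Caz}. We also use Chou's technique of deducing integrality from a $K$-theoretic invariant by bounding the virtual dimensions of the twisted sectors \cite{Chou}. Congruences of a different kind, for $K$-theoretic FJRW invariants, are due to Gu\'er\'e \cite{Gue}.

Section~\ref{sec:K} sets up the virtual structure sheaf and a form of Kawasaki's formula that sees only automorphisms of $p$-power order. In Section~\ref{sec:proof} we show that at a split prime the sectors of maximal dimension amount to a change of variables, and we identify it.

\section{$K$-theoretic FJRW theory}\label{sec:K}

From now on $p$ is a split prime. It is odd and does not divide $|G|$. We fix an embedding $\overline\Q\subset\overline\Q_p$.

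\subsection{Spin curves and the virtual structure sheaf}

A $G$-spin curve is a balanced twisted curve $\cC$, with stable coarse curve $C$, carrying line bundles $L_1,\dots,L_N$. It comes with compatible isomorphisms $M(L_1,\dots,L_N)\cong(\omega^{\log})^{\otimes\deg M}$ for the $G$-invariant Laurent monomials $M$, where $\deg X_j=q_j$. The isotropy groups act faithfully on $L=\bigoplus L_j$. We need the following standard facts \cite{FJR,PV,CLL}.

\begin{enumerate}
\item[(F1)] $\cW_{g,\vec\gamma}$ is a smooth proper Deligne--Mumford stack with projective coarse space, hence a quotient stack. It is quasi-finite over $\M_{g,k}$ and \'etale over the stack of twisted curves.
\item[(F2)] A smooth curve has a spin structure with monodromies $\vec\gamma$ if and only if the numbers $q_j(2g-2+k)-\sum_i\Theta_j(\gamma_i)$ are integers. These numbers are the degrees of the pushforwards $|L_j|$ to $C$. In genus zero the spin structure is unique up to isomorphism.
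\item[(F3)] The group $K$ of automorphisms of a spin curve that induce the identity on $C$ has order dividing a power of $|G|$. Suppose all nodes are separating. Then the spin structure is determined up to isomorphism by its restrictions to the components, and $K$ is an extension of $\prod_{\text{nodes}}\mu_e$ by $G$. Here $e$ is the order of the monodromy at the node.
\item[(F4)] The virtual class is $c\cap[\cW_{g,\vec\gamma}]$, where $c$ has codimension $-\sum_j\chi(L_j)$. It is the virtual cycle of the space of sections $\xi\in H^0(L)$, localized by the cosection
\begin{equation}\label{eq:cosection}
H^1(L)\ni\dot\xi\longmapsto\sum_j\partial_jW(\xi)\,\dot\xi_j\in H^1(\omega)=\mathbb C .
\end{equation}
This cosection vanishes only for $\xi=0$.
\item[(F5)] A marking with monodromy $J$ can be added at a smooth point, or forgotten, without changing $R\Gamma(L)$ or \eqref{eq:cosection}. The class $c$ pulls back along the forgetful map.
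\end{enumerate}

Put
\[
\cX_n:=[\cW_{g,(\vec\gamma,\phi^n)}/(S_{n_1}\times\dots\times S_{n_s})],
\]
so that the coefficient of $t^n$ in \eqref{eq:F} is $\int_{[\cX_n]^{\vir}}\pi^*\kappa$. We call the first $k$ markings \emph{heavy} and the others \emph{light}. Since $\deg\phi_a=1$, the virtual dimension $v$ of $\cX_n$ does not depend on $n$. We may assume $\deg\kappa=v$.

Let $S$ be a smooth quotient stack with a morphism $\rho:S\to\cX_n$. A \emph{Koszul model} over $S$ has two parts. The first is a complex of vector bundles $\delta:A\to B$ representing the derived pushforward of $L$. The second is a section $\vartheta$ of $B^\vee$ over the total space of $A$, such that $\langle\vartheta,\delta\rangle=0$ and $\vartheta$ induces \eqref{eq:cosection} on $\{\delta=0\}$. The $2$-periodic complex $(\Lambda^\bullet B^\vee,\iota_\delta+\vartheta\wedge)$ on $A$ is then exact off the zero section. Its even cohomology minus its odd cohomology defines a class $\cO^{\vir}\in K(S)$.

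\begin{proposition}[\cite{PV,Chi,CLL}]\label{prop:model}
Koszul models exist over $\cX_n$. For any Koszul model over $S$,
\[
\ch(\cO^{\vir})=\td(A-B)\,\rho^*c .
\]
\end{proposition}

\begin{proof}
A model with ordered markings is constructed in \cite[\S4.2]{PV}; see also \cite[\S5]{CLL}. To make it equivariant under a finite group, choose an equivariant two-term resolution. Choose also a resolution that surjects termwise onto this one and onto $A\to B$. The fibre product of its translates over the equivariant resolution is equivariant and maps to $A\to B$. Pull back $\vartheta$ and average it over the group. Both conditions on $\vartheta$ survive averaging.

The localized Chern character of the $2$-periodic complex depends only on its $K$-class \cite[\S5]{Chi}, so it equals $\ch(\cO^{\vir})\td(A)^{-1}$. Its product with $\td(B)$ is the cosection localized cycle \cite[Proposition~5.10]{CLL}, \cite{KO}. That cycle is independent of the model. For a model pulled back from $\cX_n$ it is $\rho^*c$, because localized Chern characters are bivariant.
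\end{proof}

\subsection{The $p$-part of Kawasaki's formula}

A \emph{sector} of a smooth proper Deligne--Mumford quotient stack $\cX$ is a connected component $Z$ of its inertia stack. We write $h$ for the tautological automorphism over $Z$. If $V_\lambda$ are the eigenbundles of $h$ on $V|_Z$, we put $\Tr_hV=\sum\lambda V_\lambda$.

Let $\pi:\cX\to\cM$ be a morphism of such stacks. The Riemann--Roch theorem of Kawasaki and To\"en \cite{Kaw,Toen} states that
\begin{equation}\label{eq:RR}
\ch(\pi_*\cE)\td(\cM)=\sum_Z\pi_*\Big(\frac{\ch\Tr_h\cE}{\ch\Tr_h\lambda_{-1}N_Z^\vee}\,\td(Z)\Big).
\end{equation}
The sum runs over the sectors for which $h$ maps to the identity in $\cM$.

\begin{lemma}\label{lem:idem}
There is $\varepsilon\in K(\cX)\otimes\Z_p$ such that $\ch\Tr_h\varepsilon$ is $1$ on the sectors where $h$ has $p$-power order and $0$ on all others.
\end{lemma}

\begin{proof}
Choose a vector bundle $V$, of rank $d$, on whose fibres all automorphism groups act faithfully. Let $\mathcal A\subset\prod_ZH^{\mathrm{ev}}(Z;\overline\Q_p)$ be the $\Z_p$-algebra generated by the classes $a_i=\ch\Tr_h\Lambda^iV$. On each sector, $a_i$ is an algebraic integer plus a nilpotent. Hence $\mathcal A$ is finite over $\Z_p$, and so it is a product of local rings.

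Taking the degree zero part on $Z$ and reducing gives a homomorphism $\mathcal A\to\overline{\mathbb F}_p$. Its kernel is the ideal $\mathfrak m$ generated by $p$ and the $a_i-\binom di$ exactly when all eigenvalues of $h$ reduce to $1$. This happens exactly when $h$ has $p$-power order. Any preimage of the idempotent belonging to $\mathfrak m$ has the required property.
\end{proof}

We apply this to $\cX_n$ in two cases. In the \emph{stable case}, $2g-2+k>0$ and $\cM=\M_{g,k}$. In the \emph{two-point case}, $g=0$, $\vec\gamma=(\alpha,\beta^{-1})$ is as in Theorem~\ref{thm:two}, and $\cM$ is a point. A sector is \emph{admissible} if $h$ has $p$-power order and maps to the identity in $\cM$.

Fix a Koszul model over $\cX_n$. Over a sector $Z$, the invariant part $(A^h\to B^h,\vartheta)$ defines a class $\cO_Z^{\vir}$ in the same way as above. Put
\[
c_Z:=\ch(\cO_Z^{\vir})\td(B^h-A^h),\qquad
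w_Z:=\det\big(1-h^*\mid(T_{\cX_n}+A-B)^{\mov}\big)^{-1}.
\]
Here $h^*$ is the action by pullback, and $\mov$ denotes the sum of the eigenspaces with eigenvalue different from $1$.

\begin{proposition}\label{prop:RR}
The class $\cE_n:=\pi_*(\varepsilon\,\cO^{\vir})\in K(\cM)\otimes\Z_p$ satisfies
\[
\ch(\cE_n)\td(\cM)=\sum_{Z\ \mathrm{admissible}}\pi_*\big((w_Z+\cdots)\,c_Z\cap[Z]\big),
\]
where the dots stand for classes of positive codimension.
\end{proposition}

\begin{proof}
On $A^h$, the section $\delta$ takes values in $B^h$ and $\vartheta$ vanishes on $B^{\mov}$. The Koszul complex therefore pulls back to the tensor product of the invariant Koszul complex with $\Lambda^\bullet(B^{\mov})^\vee$, where the second factor has zero differential. The class of a $2$-periodic complex in $K$-theory with supports commutes with such pullbacks, since the Tor spectral sequence is bounded; compare \cite{OS}. The excess intersection formula for the zero sections gives
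\[
\cO^{\vir}|_Z\cdot\lambda_{-1}(A^{\mov})^\vee=\cO_Z^{\vir}\cdot\lambda_{-1}(B^{\mov})^\vee .
\]
Substitute this in \eqref{eq:RR} and use Lemma~\ref{lem:idem}.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:two}}\label{sec:proof}

Section~\ref{ss:sectors} finds the sectors that contribute in dimension $v$. Section~\ref{ss:padic} studies the hypergeometric products that occur as their weights, and Section~\ref{ss:relations} adds up the contributions. The theorems are deduced in Section~\ref{ss:end}. The letters $r,r',r'',r_i$ always denote powers of $p$. They are congruent to $1$ modulo the exponent of $G$.

\subsection{Twisted sectors}\label{ss:sectors}

Let $Z$ be an admissible sector of $\cX_n$, let $C$ be one of its curves, and put $H=\langle h\rangle$. In the stable case, the \emph{core} of $C$ is the union of the components not contracted by $\pi$; it is fixed pointwise by $H$. In the two-point case, the core is the chain of components joining the heavy markings.

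If the stabilizer of a component acts nontrivially on it, the component is a $\mathbb P^1$ and the action is by rotations with two fixed points. Such a fixed point is a \emph{free pole} if it is neither a node nor a marking. For the general curve of $Z$, let $b$, $\nu$ and $m_a$ be the numbers of $H$-orbits of free poles, of nodes, and of light markings of type $\phi_a$.

\begin{lemma}\label{lem:quot}
Taking the quotient by $H$ and stabilizing defines a morphism $\rho:Z\to\cX_m$ over $\cM$. It satisfies
\[
c_Z=\rho^*c,\qquad \dim Z\le\dim\cX_m+b-\nu .
\]
\end{lemma}

\begin{proof}
Since $p$ is odd, no element of $H$ exchanges the branches of a node. Linearizing the action shows that free poles cannot specialize to nodes or markings. They therefore form a divisor that is finite and \'etale over $Z$. Mark them with monodromy $J$, using (F5).

Consider the family of stacks $[\cC/H]$. At a point where $\cC$ has isotropy $\mu_e$, its isotropy group is the product of $\mu_e$ and a $p$-group. The $p$-group acts trivially on the fibre of $\omega^{\log}$: at markings and nodes this follows by taking residues, and elsewhere the group acts trivially on a neighbourhood. It therefore acts on the fibre of $L$ through $G$, hence trivially. So the $L_j$ descend to line bundles $L'_j$ on the family $\cC'$ obtained by removing the $p$-parts of the isotropy groups.

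A coordinate $z$ on a branch of $\cC$ is replaced on $\cC'$ by some $z^r$. Because $r\equiv1\pmod e$, the group $\mu_e$ acts on $z^r$ as it does on $z$. Thus $\cC'$ is balanced and all monodromies are unchanged. The trace map identifies the $H$-invariant part of the pushforward of $\omega^{\log}_{\cC}$ with $\omega^{\log}_{\cC'}$. With this identification $(\cC',L')$ is a family of spin curves of genus $g$. It is stable, since a rotated component has its two fixed points and at least one further orbit of special points.

The derived pushforward of $L'$ is $A^h\to B^h$. The trace is compatible with the maps $H^1(\omega)\to\mathbb C$, so the cosection of $(\cC',L')$ is the restriction of that of $(\cC,L)$. Now forget the images of the free poles. This defines $\rho$, and (F5) and Proposition~\ref{prop:model} give $c_Z=\rho^*c$. In the stable case the contraction of $C$ defining $\pi$ is $H$-invariant, so $\pi\rho=\pi$.

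Finally, only finitely many points of $Z$ have a given quotient curve with its $k+|m|+b$ markings, and this curve has at least $\nu$ nodes. Hence $\dim Z\le3g-3+k+|m|+b-\nu$.
\end{proof}

\begin{definition}
Let $\zeta_1,\dots,\zeta_l$ be roots of unity of orders $r_1,\dots,r_l>1$. We define recursively a \emph{tower} of type $(a;\zeta_1,\dots,\zeta_l)$ with automorphism $h'$. For $l=0$ it is a light marking of type $\phi_a$. For $l>0$ it is a $\mathbb P^1$, attached at $\infty$, on which $h'$ acts by $z\mapsto\zeta_1z$. At each $r_1$-th root of unity this $\mathbb P^1$ carries a tower of type $(a;\zeta_2,\dots,\zeta_l)$ with automorphism $h'^{\,r_1}$.
\end{definition}

Such a tower has $r_1\cdots r_l$ light markings, permuted cyclically by $h'$, and $l$ orbits of nodes, counting the attaching node. By (F2) and induction, each node has monodromy $\phi_a$ on the branch nearer the core.

\begin{lemma}\label{lem:tower}
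We have $\dim Z\le\dim\cX_m$. If $\rho$ dominates a component of $\cX_m$, then the general curve of $Z$ is a smooth core, containing all heavy markings, with towers attached.
\end{lemma}

\begin{proof}
The core contains no free pole. In the two-point case this is because each of its components has two $H$-fixed special points.

The other components form trees. Each tree meets the core in one node or, in the stable case, possibly in two $H$-fixed nodes. Choose one of these as its root. For a component $D$ of the tree, let $x_D$ be the node through which the path to the root leaves $D$. The map $D\mapsto x_D$ is injective and equivariant. The stabilizer of $D$ fixes $x_D$, so $D$ contains at most one free pole. Thus $b\le\nu$, and Lemma~\ref{lem:quot} gives the inequality.

If $\rho$ dominates a component, then $b=\nu$. So every node is of the form $x_D$, which forces the core to be smooth and connected. Moreover every $D$ outside the core is rotated about $x_D$ and a free pole, so it contains no heavy marking. The general curve of $\cX_m$ is smooth. The quotient of each tree must therefore be contracted when the poles are forgotten, and so it carries exactly one light marking. Consequently the special points of $D$ other than $x_D$ form a single orbit under its stabilizer, and the tree is a tower.
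\end{proof}

Fix a general point of $\cX_m$, with coarse curve $C'$. A \emph{decoration} of $C'$ assigns a tower type $(a;\zeta_1,\dots,\zeta_l)$ to each light marking of type $\phi_a$. It also includes a root of unity $\zeta_0$, of order $r_0$, by which $h$ rotates the core. In the stable case $\zeta_0=1$. In the two-point case the core is the cyclic cover of $C'$ of degree $r_0$ branched at the heavy markings, with $\alpha$ at $0$ and $\beta^{-1}$ at $\infty$.

\begin{lemma}\label{lem:degree}
The points of admissible sectors lying over the chosen point of $\cX_m$ are sorted by decorations. The points with a given decoration contribute
\[
\frac1{r_0}\prod_{\text{\rm light markings of }C'}\ \prod_{i=1}^l\frac1{e_ar_i}
\]
to the degrees of the maps $\rho$, where $e_a$ is the order of $\phi_a$.
\end{lemma}

\begin{proof}
Only dominant sectors meet the fibre, so Lemma~\ref{lem:tower} applies. Sectors are smooth and the characteristic is zero, so the degree is the cardinality of the fibre as a groupoid.

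A decoration determines the coarse curve $C$ and its automorphism $\bar h$ up to isomorphism over $C'$. An automorphism of a tower that commutes with $h'$ is a power of $h'$, since $h'$ permutes the markings cyclically. Hence the pair $(C,\bar h)$ has $r_0\prod\prod r_i$ automorphisms over $C'$.

By (F2) and (F3), there is exactly one spin structure on $C$ compatible with the given one on $C'$, and $\bar h$ lifts to it. The group $K$ of (F3) has order prime to $p$. By Sylow's theorem the lifts of $p$-power order form a single $K$-conjugacy class. The centralizer $K^h$ has order $|G|\prod\prod e_a$, with one factor $e_a$ for each orbit of nodes. There are $|G|$ identifications of the quotient with the given spin curve over $C'$. Dividing this by the total number of automorphisms gives the formula.
\end{proof}

\subsection{A $p$-adic identity}\label{ss:padic}

Let $\alpha,\beta$ be narrow with $\deg\beta=\deg\alpha+1$. Write $\alpha_j=\Theta_j(\alpha)$ and $\beta_j=\Theta_j(\beta)$. The numbers $\ell_j(r):=(r-1)(\beta_j-\alpha_j)$ are integers with sum $r-1$. For $c\in\Z_p$ we regard $y^c$ as an element of $\Z_p[\![y-1]\!]$. Define
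\[
U_r(y)=U_r^{\alpha,\beta}(y):=\prod_{j=1}^N\ \prod_{i=0}^{\ell_j(r)-1}(1-y^{\beta_j+i})\Big/\prod_{i=1}^{r-1}(1-y^i).
\]
For $\ell<0$, the product $\prod_{i=0}^{\ell-1}$ means $1/\prod_{i=\ell}^{-1}$, and we use the analogous convention for sums.

\begin{lemma}\label{lem:U}
\begin{enumerate}
\item No exponent occurring in $U_r$ lies in $r\Z_p$, and $U_r$ is a unit of $\Z_p[\![y-1]\!]$.
\item $U_{pr}(1)\equiv u(\alpha,\beta)\,U_r(1)\pmod{pr}$.
\item If $\zeta$ has order $r'$, then $U_{r'r''}(\zeta)=U_{r'}(\zeta)\,U_{r''}(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The exponent $c\in\beta_j+\Z$ occurs in the $j$-th product with multiplicity
\[
\mu_r(c)=\mathbf 1[c\ge\beta_j]-\mathbf 1[c\ge\alpha_j+r(\beta_j-\alpha_j)].
\]
The elements of $\beta_j+\Z$ lying in $r'\Z_p$ are the $r'c$ with $c\in\beta_j+\Z$. Since $0<\alpha_j,\beta_j<1$, we have $\mu_{r'r''}(r'c)=\mu_{r''}(c)$. The denominator behaves in the same way. Therefore
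\begin{equation}\label{eq:divisible}
\text{the factors of $U_{r'r''}(y)$ with exponent in $r'\Z_p$ multiply to } U_{r''}(y^{r'}).
\end{equation}
For $r''=1$ there are no such factors, which is the first claim of (1).

Taking $r'=p$ gives $U_{pr}(y)=V_r(y)U_r(y^p)$. Here $V_r$ is a product of factors $(1-y^c)^{\pm1}$ with $c\in\Z_p^\times$, equally many of each sign. So $V_r$ is a unit, and (1) follows by induction.

Recall that $\Gamma_p(c+1)/\Gamma_p(c)$ is $-c$ for $c\in\Z_p^\times$ and $-1$ otherwise, that $\Gamma_p(0)=1$, and that $\Gamma_p$ preserves congruences modulo powers of $p$ \cite[Chapter~7]{Rob}. Hence
\[
V_r(1)=-\frac1{\Gamma_p(pr)}\prod_j\frac{\Gamma_p(\alpha_j+pr(\beta_j-\alpha_j))}{\Gamma_p(\beta_j)}\equiv u(\alpha,\beta)\pmod{pr}.
\]
This proves (2).

In $U_{r'r''}/U_{r'}$ the $j$-th product runs over $r'\ell_j(r'')$ consecutive exponents, and the denominator over $r'(r''-1)$. By \eqref{eq:divisible} and (1), the exponents in $r'\Z_p$ contribute $U_{r''}(1)$ at $y=\zeta$. The other exponents contribute $\prod_{i=1}^{r'-1}(1-\zeta^i)=r'$ for each full period. These factors cancel because $\sum_j\ell_j(r'')=r''-1$. This proves (3).
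\end{proof}

For $\eta\in1+(y-1)\Z_p[\![y-1]\!]$ define
\[
E_r:=\frac1r\sum_{\zeta\text{ of order }r}\eta(\zeta)U_r(\zeta),
\qquad
E^{\alpha,\beta}_\eta(\Psi):=\sum_{i\ge0}E_{p^i}\Psi^i\in\Q_p[\![\Psi]\!].
\]

\begin{lemma}\label{lem:E}
$E^{\alpha,\beta}_\eta(\Psi)\in\big(1-p^{-1}u(\alpha,\beta)\Psi\big)\cdot\big(1+\Psi\Z_p[\![\Psi]\!]\big)$.
\end{lemma}

\begin{proof}
Put $P=\sum_ip^{-i}U_{p^i}(1)\Psi^i$. By Lemma~\ref{lem:U}(3), the coefficient of $\Psi^i$ in $E_\eta^{\alpha,\beta}P$ is
\[
\frac1r\sum_{\zeta^r=1}\eta(\zeta)U_r(\zeta),\qquad r=p^i .
\]
This is the constant term of the image of $\eta U_r$ in $\Z_p[y]/(y^r-1)$, so it lies in $\Z_p$. Thus $E_\eta^{\alpha,\beta}P\in1+\Psi\Z_p[\![\Psi]\!]$. By Lemma~\ref{lem:U}(2), the same holds for $(1-p^{-1}u(\alpha,\beta)\Psi)P$. Divide the first series by the second.
\end{proof}

\subsection{Relations between FJRW invariants and $K$-invariants}\label{ss:relations}

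Let $\Psi$ act on power series in $x=(x_1,\dots,x_s)$ without constant term by $x_a\mapsto x_a^p$. Put
\[
\eta_a(y):=\frac{y^{-1}-1}{e_a(1-y^{1/e_a})}\in1+(y-1)\Z_p[\![y-1]\!],
\]
and define $t_a(x)\in x_a+x_a^2\,\Q_p[\![x_a]\!]$ by
\begin{equation}\label{eq:t}
E^{J,\phi_a}_{\eta_a}(\Psi)\,t_a(x)=x_a .
\end{equation}

We use one elementary formula. Suppose $z\mapsto\zeta z$ acts on a line bundle of degree $d$ on $\mathbb P^1$, and pullback multiplies a generator over $\mathbb A^1$ by $\zeta^c$. Then, as a sum of characters,
\begin{equation}\label{eq:char}
H^0-H^1=\sum_{i=0}^{d}[\zeta^{c+i}].
\end{equation}
For $|L_j|$ and an automorphism of $p$-power order, $c=q_j$ if $0$ is unmarked, and $c=\Theta_j(\alpha)$ if $0$ has monodromy $\alpha$. Indeed, this holds for the $|G|$-th tensor power by the spin isomorphism, and $|G|$ is prime to $p$.

\begin{proposition}\label{prop:stable}
In the stable case, $\Delta\cdot F_{g,\vec\gamma}(\kappa;t(x))\in\Z_p[\![x]\!]$, with $\Delta$ as in Theorem~\ref{thm:main}.
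\end{proposition}

\begin{proof}
By Proposition~\ref{prop:RR} and Lemmas~\ref{lem:quot} and~\ref{lem:tower}, the class $\ch(\cE_n)$ has no component of dimension greater than $v$. Its component of dimension $v$ is
\begin{equation}\label{eq:top}
\sum_Zw_Z\,\pi_*\big(c\cap\rho_*[Z]\big),
\end{equation}
summed over the dominant sectors.

We compute $w_Z$ at a general curve. All nodes are narrow, so $R\Gamma(L)$ is the direct sum of the contributions of the components. Likewise $T_{\cX_n}$ is the sum of the deformations of the components and the smoothings of the nodes. The core contributes no moving part.

Let $D$ be a component of a tower of type $\phi_a$, rotated by $\zeta$ of order $r>1$. We list the eigenvalues of the corresponding power of $h$, taking $(\alpha,\beta)=(J,\phi_a)$.
\begin{itemize}
\item The deformation space $H^1(T_D(-\infty-\mu_r))$ has eigenvalues $\zeta,\dots,\zeta^{r-2}$, by \eqref{eq:char} with $c=-1$ and $d=1-r$.
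\item The smoothing of the coarse node $x_D$ has eigenvalue $\zeta$. The smoothing of the twisted node therefore has eigenvalue $\zeta^{1/e_a}$.
\item The bundle $|L_j|$ has degree $-1-\ell_j(r)$ on $D$ by (F2). Since $q_j-\ell_j(r)\equiv\beta_j\pmod r$, formula \eqref{eq:char} gives $R\Gamma(D,L_j)=-\sum_{i=0}^{\ell_j(r)-1}[\zeta^{\beta_j+i}]$.
\end{itemize}
None of these eigenvalues is $1$, by Lemma~\ref{lem:U}(1). The orbit of $D$ carries the induced representation, and induction does not change $\det(1-h^*)$. So this orbit contributes to $w_Z$ the factor
\[
\frac{1-\zeta^{-1}}{1-\zeta^{1/e_a}}\,U_r^{J,\phi_a}(\zeta).
\]
Its product with the factor $1/(e_ar)$ from Lemma~\ref{lem:degree} is $-r^{-1}\eta_a(\zeta)U_r^{J,\phi_a}(\zeta)$.

Record the light markings of $C$ by the variables $x_a$. The sum over all towers at one light marking of $C'$ is then
\[
\sum_{l\ge0}\big(1-E^{J,\phi_a}_{\eta_a}(\Psi)\big)^l\,x_a=t_a(x).
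\]
It follows that the integral of $\kappa$ against \eqref{eq:top} is the coefficient $f_n$ of $x^n$ in $F_{g,\vec\gamma}(\kappa;t(x))$.

Let $\mathcal K\in K(\M_{g,k})$ be the product of $K$-theoretic Chern classes corresponding to $\kappa$, so that $\ch\mathcal K$ is $\kappa$ plus terms of higher degree. Then $\ch(\cE_n\mathcal K)$ is concentrated in dimension zero and has degree $f_n$. Choose a generically finite surjection $Y\to\M_{g,k}$ from a smooth projective variety, and let $\Delta$ be its degree. The Hirzebruch--Riemann--Roch theorem gives $\Delta f_n=\chi(Y,\cE_n\mathcal K)\in\Z_p$.

If $p>2g+1$, no point of $\M_{g,k}$ has an automorphism of order $p$. For $g\ge2$ this is because automorphisms act faithfully on $H^1(C,\Z)$, and for $g\le1$ it is classical. Apply \eqref{eq:RR} and Lemma~\ref{lem:idem} to the map from $\M_{g,k}$ to a point. Only the untwisted sector remains, and $f_n=\chi(\M_{g,k},\varepsilon\,\cE_n\mathcal K)\in\Z_p$.
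\end{proof}

\begin{proposition}\label{prop:two}
In the two-point case, $E^{\alpha,\beta}_1(\Psi)\,F(t(x))\in\Z_p[\![x]\!]$.
\end{proposition}

\begin{proof}
Now $v=0$, and the degree of \eqref{eq:top} is $\cE_n\in\Z_p$. The towers contribute as before. It remains to find the weight of a core rotated by $\zeta$ of order $r$. Let $\mathrm{reg}$ be the regular representation of $\mu_r$.

The core has $2+r|m|$ special points, and by \eqref{eq:char} its deformation space is $|m|\,\mathrm{reg}-[1]$. Let $\chi_j'$ be the Euler characteristic of the $j$-th line bundle on $C'$. By (F2), the bundle $|L_j|$ on the core has Euler characteristic $r\chi_j'-\ell_j(r)$. Formula \eqref{eq:char} with $c=\alpha_j$ gives
\[
R\Gamma(L_j)=\chi_j'\,\mathrm{reg}-\sum_{i=0}^{\ell_j(r)-1}[\zeta^{\beta_j+i}].
\]
Since $v=0$, we have $|m|+\sum_j\chi_j'=1$. So one copy of $\mathrm{reg}^{\mov}$ remains, and the weight of the core is $U_r^{\alpha,\beta}(\zeta)$.

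Lemma~\ref{lem:degree} supplies a factor $1/r$, and every tower now occurs $r$ times on $C$. Hence
\[
\sum_{n\ne0}\cE_nx^n=\sum_r\frac1r\sum_{\zeta\text{ of order }r}U_r^{\alpha,\beta}(\zeta)\,F(t(x^r))=E_1^{\alpha,\beta}(\Psi)\,F(t(x)).\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof}\label{ss:end}

By \eqref{eq:t} and Lemma~\ref{lem:E},
\begin{equation}\label{eq:y}
y_a:=t_a(x)-\frac{u_a}p\,t_a(x^p)\in x_a\Z_p[\![x_a]\!].
\end{equation}
The Dieudonn\'e--Dwork lemma says that for $f\in xR[1/p][\![x]\!]$, the series $\exp f$ has coefficients in $R$ if and only if $f^\sigma(x^p)-pf(x)\in pR[\![x]\!]$. For $f=\Omega_at_a(x)$ this difference is $-p\Omega_ay_a$. Hence, after the substitution $t=t(x)$,
\[
Q_a-1\in\Omega_ax_a+x_a^2R[\![x_a]\!],\qquad\text{and so}\qquad R[\![Q-1]\!]=R[\![x]\!].
\]
Theorem~\ref{thm:main} now follows from Proposition~\ref{prop:stable}.

For Theorem~\ref{thm:two}, Proposition~\ref{prop:two} and Lemma~\ref{lem:E} give
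\[
F(t(x))-\frac{u(\alpha,\beta)}p\,F(t(x^p))\in\Z_p[\![x]\!].
\]
By \eqref{eq:y} we have $pt_a(x)/u_a=t_a(x^p)+py_a/u_a$. In multi-index notation, Taylor's formula reads
\[
F\Big(\frac{pt(x)}u\Big)-F(t(x^p))=\sum_{i\neq0}\frac{p^{|i|}}{i!}\Big(\frac yu\Big)^i(\partial^iF)(t(x^p)).
\]
For $i\ne0$, the derivative $\partial^iF$ is a genus zero correlation function with at least three heavy markings. So $(\partial^iF)(t(x^p))$ is integral by Proposition~\ref{prop:stable}. Also $p^{|i|}/i!\in p\Z_p$. The right side thus lies in $p\Z_p[\![x]\!]$, and Theorem~\ref{thm:two} follows.

\begin{proof}[Proof of Corollary~\ref{cor}]
By Mahler's theorem, $\mu\mapsto\int Q^z\,d\mu(z)$ identifies $R$-valued measures on $\Z_p^s$ with $R[\![Q-1]\!]$. Expanding in $t$ gives (1).

The expression in (2) equals $\Omega_1^n\int z^n(\Omega_1^{p-1}z^{p-1}-u_1)^l\,d\mu$. We have $\Omega_1^{p-1}\equiv\sigma(\Omega_1)/\Omega_1=u_1\pmod p$. So the integrand is divisible by $p^l$ on $\Z_p^\times$ and by $p^n$ on $p\Z_p$.

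For (3), suppose $P(t,F)=0$ for a polynomial $P$ over $\Q$ with $P(0,\cdot)\neq0$. Fix a split prime. The function $t=\Omega_1^{-1}\log Q$ vanishes at all $p$-power roots of unity. So the bounded series $P(0,F)$ has infinitely many zeros in the disc $|Q-1|<1$. By Weierstrass preparation it is zero, and $F$ is constant.
\end{proof}

\begin{remark}
Let $s=1$ and write the two-point function as $F=\sum I_nt^n/n!$. The argument for Corollary~\ref{cor}(2), applied with $n=l=1$ to the series in Theorem~\ref{thm:two}, gives
\[
I_p\equiv\big(u(J,\phi)-u(\alpha,\beta)\big)\,I_1\pmod p .
\]
This can be tested on the quintic with $p=11$, $\phi=\alpha=J^2$ and $\beta=J^3$. By Lemma~\ref{lem:U}(2),
\[
u(J,\phi)\equiv\frac{(\frac25\cdot\frac75)^5}{10!}\equiv-1,\qquad
u(\alpha,\beta)\equiv\frac{(\frac35\cdot\frac85)^5}{10!}\equiv1\pmod{11}.
\]
The prediction $I_{11}/I_1\equiv-2$ agrees with \eqref{eq:quintic}, which gives $I_{11}/I_1=717000/5^{10}$.
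\end{remark}

\end{document}
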